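\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=1.15in]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\kk}{\mathbf k}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\ord}{ord}
\numberwithin{equation}{section}
\title[Successive minima of algebraic matrices]{Successive minima and
singularity of algebraic matrices in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We determine the asymptotic behavior of all successive minima along
the diagonal orbit of an arbitrary matrix of algebraic Laurent series
over a finite field. At time $t$, the logarithmic minima agree with a
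self-similar function up to an error $O(\sqrt t)$, and this error is
best possible. The limiting function is a Frobenius limit of
Harder--Narasimhan polygons. The same result holds for arbitrary
weights at finitely many places.

Conversely, every self-similar integral template whose ratio is a power
of the size of the ground field comes from an algebraic matrix. In
particular, Schmidt's problem on $k$-singular vectors has algebraic
solutions that diverge at linear speed and are not trivially singular,
which is impossible over the real numbers. We also show that the uniform
exponents of totally irrational algebraic pairs are exactly the rational
numbers in $[2,\infty)$.

The asymptotic formula is proved by treating the algebraic coefficients
as constants and comparing two spaces of sections through a Frobenius
substitution.
\end{abstract}
\maketitle

\section{Introduction}
Let $\F_q$ be a finite field of characteristic $p$, and put
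$K=\F_q(X)$ and $K_\infty=\F_q((1/X))$, with $|X|=q$. Vectors carry the
maximum norm. Let $m,n\geq1$ and $d=m+n$. A matrix
$A\in M_{m,n}(K_\infty)$ and a time $t\geq0$ determine the norm
\[
 \|(u,v)\|_{A,t}=\max\{q^{t/m}|u+Av|,\ q^{-t/n}|v|\}
 \qquad\text{on }K_\infty^m\times K_\infty^n.
\]
Let $h_{A,i}(t)$ be the logarithm in base $q$ of the $i$th successive
minimum of $\F_q[X]^d$ for this norm, and put
$h_A=(h_{A,1},\ldots,h_{A,d})$. We call $A$ \emph{algebraic} if its
entries are algebraic over $K$.

For real matrices, the corresponding functions are the subject of the
parametric geometry of numbers of Schmidt and Summerer \cite{SS} and Roy
\cite{Roy}. Das, Fishman, Simmons and Urba\'nski \cite{DFSU} describe
them by piecewise-linear maps called templates. In their terminology, $A$
is \emph{$k$-singular} if $h_{A,k-1}\to-\infty$ and
$h_{A,k+1}\to+\infty$, and \emph{trivially singular} if some gap
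$h_{A,i+1}-h_{A,i}$ tends to infinity. Schmidt's conjecture on the
existence of $k$-singular vectors was proved by Moshchevitin
\cite{Moshchevitin}, and Mirzadeh \cite{Mirzadeh} recently completed the
computation of the dimension of the set of $k$-singular matrices.

For a real \emph{algebraic} matrix, the parametric form of the Subspace
Theorem gives
\begin{equation}\label{eq:real}
 h_A(t)=t\lambda+o(t)
\end{equation}
for a vector $\lambda\in\R^d$; see Faltings and W\"ustholz \cite{FW} and
Breuillard and de Saxc\'e \cite{BdS}. Thus such a matrix can diverge at
linear speed only by being trivially singular.

Roy and Waldschmidt \cite{RW} carried the parametric theory over to
function fields. In positive characteristic, however, \eqref{eq:real}
fails already for $d=2$, as Mahler \cite{Mahler} showed. Series related
to a Frobenius power of themselves by a M\"obius transformation were
studied by Voloch \cite{Voloch}, de Mathan \cite{dM}, Schmidt
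\cite{Schmidt} and Thakur \cite{Thakur}. Bounds of Thue type for other
series are due to Osgood \cite{Osgood} and to Lasjaunias and de Mathan
\cite{LdM}. Our main result gives the replacement for \eqref{eq:real} in
every dimension, with no hypothesis on the algebraic entries.

\begin{theorem}\label{thm:main}
Let $A\in M_{m,n}(K_\infty)$ be algebraic. There are a power $q_0>1$ of
$q$ and a Lipschitz map $f_A:[0,\infty)\to\R^d$ such that
$f_A(q_0t)=q_0f_A(t)$ for all $t$, and
\begin{equation}\label{eq:main}
 h_A(t)=f_A(t)+O_A(\sqrt t)\qquad(t\geq1).
\end{equation}
\end{theorem}

The map $f_A$ is given by formulas \eqref{eq:limit} and \eqref{eq:fA}
below. Theorem~\ref{thm:main} is the one-parameter case of
Theorem~\ref{thm:general}, which allows arbitrary weights at finitely
many places and therefore covers diagonal actions of higher rank.

The error in \eqref{eq:main} cannot be improved. Let $\alpha$ be the root
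of $Y^4+Y^2-XY+1$ in $\F_3((1/X))$. Lasjaunias \cite{Lasjaunias} proved
that there are $c_1,c_2>0$ for which the inequality
\[
 |\alpha-u/v|\leq|v|^{-2}q^{-c\sqrt{\deg v}}
\]
has infinitely many solutions $u/v\in K$ when $c=c_1$ and only finitely
many when $c=c_2$. Hence $f_\alpha=0$, whereas
$\limsup_{t\to\infty}|h_{\alpha,1}(t)|/\sqrt t>0$.

We next turn to the converse. An \emph{integral template} is a continuous
map $f:[0,\infty)\to\R^d$ with $f(0)=0$ and $f_1\leq\cdots\leq f_d$ such
that:
\begin{enumerate}
 \item between consecutive integer multiples of $mn/d$, exactly $m$
 coordinates have constant slope $1/m$ and the others have constant slope
 $-1/n$;
 \item $f_1+\cdots+f_j$ is convex on each interval where $f_j<f_{j+1}$.
\end{enumerate}

\begin{theorem}\label{thm:realization}
Let $Q>1$ be a power of $q$, and let $f$ be an integral template with
$f(Qt)=Qf(t)$ for all large $t$. Then $h_A=f+O(1)$ for some algebraic
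$A\in M_{m,n}(K_\infty)$.
\end{theorem}

For $d=2$ this is the continued fraction construction of
\cite{Schmidt,Thakur}. In higher dimension it produces singular algebraic
vectors of a kind that \eqref{eq:real} rules out over $\R$.

\begin{corollary}\label{cor:singular}
Let $m=1$ and $2\leq k\leq d-1$. There are $c>0$ and an algebraic vector
$A$, not trivially singular, such that for all large $t$,
\[
 h_{A,k-1}(t)\leq-ct,\qquad h_{A,k+1}(t)\geq ct.
\]
\end{corollary}

The \emph{uniform exponent} $\widehat\omega(A)$ is the supremum of those
$\omega$ for which the system $|v|\leq H$, $|u+Av|\leq H^{-\omega}$ has a
nonzero solution in $\F_q[X]^d$ for every large $H$. By
Theorem~\ref{thm:main}, the uniform exponent of an algebraic matrix is
determined by the maximum of $f_{A,1}(t)/t$ on $[1,q_0]$. For pairs we
obtain its exact spectrum.

\begin{theorem}\label{thm:pairs}
As $A=(\alpha,\beta)\in M_{1,2}(K_\infty)$ ranges over algebraic pairs
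with $1,\alpha,\beta$ linearly independent over $K$, the set of values of
$\widehat\omega(A)$ is $\mathbb Q\cap[2,\infty)$.
\end{theorem}

Finally, the formula for $f_A$ can be used to show that it vanishes. In
that case \eqref{eq:main} gives an inequality of Schmidt type with a
square-root error in place of the usual $\varepsilon$.

\begin{theorem}\label{thm:vanishing}
\leavevmode
\begin{enumerate}
 \item Let $K'\subset K_\infty$ be a finite extension of $K$ whose degree
 is divisible by $d$. The matrices $A\in M_{m,n}(K')$ with $f_A=0$ are
 dense in $M_{m,n}(K_\infty)$.
 \item Let $\xi\in K_\infty$ have degree $(n+1)l$ over $K$. Suppose that
 the Newton polygon of its minimal polynomial at some place of $K$ has
 vertices at $l,2l,\ldots,nl$. Then there is $c>0$ such that
 \[
  |a_0+a_1\xi+\cdots+a_n\xi^n|\geq q^{-n\eta-c(1+\sqrt\eta)}
 \]
 whenever $a_0,\ldots,a_n\in\F_q[X]$ are not all zero and have degree at
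 most $\eta$.
\end{enumerate}
\end{theorem}

We do not know whether $\widehat\omega(A)$ can be irrational for an
algebraic matrix when $d\geq4$, or whether an algebraic matrix can be
singular without diverging at linear speed. Our method uses Frobenius and
gives nothing new for real algebraic numbers.

\medskip
\noindent\textbf{Outline of the proof.}
The logarithmic minima are proportional to the slopes of a vector bundle
on the curve over which all conjugates of $A$ are defined. In
Section~\ref{sec:bundles} we introduce a second, \emph{frozen} bundle, in
which these conjugates are regarded as constants. Its polygons increase
under Frobenius rescaling and so have a self-similar limit.

Section~\ref{sec:substitution} contains the main step. We show that the
true polygon at weight $Qc$ is $Q$ times the frozen polygon at weight $c$,
with an error $O(Q+|c|)$. The comparison uses the substitution
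$a\otimes b\mapsto ab^Q$. The observation that this substitution is
injective when $a$ has small degree comes from Bombieri's account of
Stepanov's method \cite{Bombieri}. Frobenius limits of Harder--Narasimhan
polygons are familiar from \cite{Langer} and from Hilbert--Kunz theory
\cite{Brenner}. Balancing the two errors in Section~\ref{sec:limit} proves
Theorem~\ref{thm:main}.

Section~\ref{sec:degeneration} proves Theorem~\ref{thm:vanishing} by
specializing the frozen constants. Section~\ref{sec:realization} proves
the remaining results, combining Roy's construction of successive bases
\cite{Roy,RW} with the Frobenius periodicity of \cite{Schmidt,Thakur}.

\section{Weighted bundles and their polygons}\label{sec:bundles}

Let $C$ be a smooth projective geometrically connected curve of genus $g$
over $F=\F_{q_0}$, and let $L=F(C)$. Fix a nonempty finite set
$S\subset C(F)$ and a point $o\in C(F)\setminus S$. For each $x\in S$, fix
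linearly independent linear forms $\ell_{x,1},\ldots,\ell_{x,d}$ on $L^d$.
Implied constants depend only on these data. For a divisor $D$, we write
$H^0(D)\subset L$ for its Riemann--Roch space.

A \emph{weight} is a real vector $w=(w_{x,i})_{x\in S,\,1\leq i\leq d}$,
and $|w|=\sum|w_{x,i}|$. If $w$ is integral, let $E(w)$ be the vector
bundle with generic fiber $L^d$ that equals $\cO_C^d$ outside $S$ and whose
local sections at $x\in S$ are defined by
\begin{equation}\label{eq:conditions}
 \ord_x\ell_{x,i}(v)\geq w_{x,i}\qquad(1\leq i\leq d).
\end{equation}
For a subspace $U\subset L^d$ of dimension $r$, choose a generator $\omega$
of $\bigwedge^rU$. For any real weight $w$, put
\begin{equation}\label{eq:degree}
 \deg_wU=\sum_{x\in S}\min_{|I|=r}
 \Big(\ord_x\ell_{x,I}(\omega)-\sum_{i\in I}w_{x,i}\Big)
 +\sum_{x\notin S}\deg(x)\ord_x\omega.
\end{equation}
Here $\ell_{x,I}=\bigwedge_{i\in I}\ell_{x,i}$, and the order of a vector
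is the least order of its coordinates. For integral $w$, this is the degree
of the subbundle of $E(w)$ with generic fiber $U$.

Let $P_0(w),\ldots,P_d(w)$ be the least concave majorant of
$r\mapsto\sup_{\dim U=r}\deg_wU$. For integral $w$, it is the
Harder--Narasimhan polygon of $E(w)$. By \eqref{eq:degree},
\begin{equation}\label{eq:lipschitz}
 |P_r(w)-P_r(w')|\leq|w-w'|.
\end{equation}
We recall two standard facts about such polygons.

\begin{lemma}[Sections and gaps]\label{lem:standard}
Let $E$ be a vector bundle of rank $d$ on a smooth projective curve of
genus $g$, over any field, with a rational point $x$. Let $(P_r)$ be its
polygon, and put $\mu_r=P_r-P_{r-1}$.
\begin{enumerate}
 \item For $y\in\Z$,
 $h^0(E(yx))=\max_{0\leq r\leq d}(P_r+ry)+O_{d,g}(1)$.
 \item If $\mu_r>\mu_{r+1}$, then a subbundle of rank $r$ whose degree
 exceeds $P_r-(\mu_r-\mu_{r+1})$ has degree $P_r$.
\end{enumerate}
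\end{lemma}

\begin{proof}
For (1) we may take $y=0$. Riemann--Roch, applied to a subbundle of degree
$\max_rP_r$, gives the lower bound. A semistable bundle of slope $\mu$ has
no sections after twisting by $-(\lfloor\mu\rfloor+1)x$, so its $h^0$ is at
most its rank times $\max\{\mu+1,0\}$. Summing over the Harder--Narasimhan
quotients gives the upper bound.

For (2), let $U'$ be the rank $r$ step of the Harder--Narasimhan
filtration, and let $U\neq U'$ have rank $r$. Then $U\cap U'$ has rank
$r-j$ with $j\geq1$, and
\[
 \deg U+P_r\leq\deg(U\cap U')+\deg(U+U')
 \leq P_{r-j}+P_{r+j}\leq2P_r-(\mu_r-\mu_{r+1}).\qedhere
\]
\end{proof}

\smallskip
\noindent\textit{The frozen bundle.}
Let $\kk$ be a second copy of $L$, and let $\widehat C$ be the curve
obtained from $C$ by extending the constants from $F$ to $\kk$. Its
function field $\widehat L$ is the fraction field of $\kk\otimes_FL$. Let
$\widehat\ell_{x,i}$ be the form obtained from $\ell_{x,i}$ by replacing
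each coefficient $a$ by $a\otimes1$. These forms have \emph{constant}
coefficients on $\widehat C$.

Applying the preceding definitions to $\widehat C$ and
$\widehat\ell_{x,i}$ gives bundles $\widehat E(w)$, degrees
$\widehat\deg_w$ and polygons $\widehat P_r(w)$. Dimensions of spaces of
sections on $\widehat C$ are taken over $\kk$. The bundle $\widehat E(0)$
is trivial, so \eqref{eq:lipschitz} gives
\begin{equation}\label{eq:size}
 |\widehat P_r(w)|\leq|w|,\qquad |P_r(w)|\leq|w|+O(1).
\end{equation}

Multiplying $\ell_{x,i}$ by an element of $L^\times$ does not change the
frozen degrees, and changes $P_r$ by a bounded amount. We may therefore
assume that the coefficients of $\ell_{x,i}$ are regular at $x$.

\section{The Frobenius substitution}\label{sec:substitution}

Let $Q\geq1$ be a power of $q_0$. The map
\[
 \kk\otimes_FL\longrightarrow L,\qquad
 \zeta=\sum_la_l\otimes b_l\longmapsto\zeta^{[Q]}=\sum_la_lb_l^Q,
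\]
is a homomorphism of $F$-algebras. We apply it to vectors coordinatewise.
It takes the frozen forms to the original ones:
\begin{equation}\label{eq:intertwine}
 \widehat\ell_{x,i}(v)^{[Q]}=\ell_{x,i}(v^{[Q]}).
\end{equation}

\begin{lemma}[Orders under substitution]\label{lem:orders}
Let $x\in S$, and let $W\subset L$ be an $F$-subspace whose nonzero
elements have order in $[0,Q)$ at $x$. If $0\neq\zeta\in W\otimes_FL$, then
$\zeta^{[Q]}\neq0$ and
\[
 Q\ord_x\zeta\leq\ord_x\zeta^{[Q]}<Q(\ord_x\zeta+1),
\]
where $\ord_x\zeta$ is computed on $\widehat C$.
\end{lemma}

\begin{proof}
Since $x$ is rational, $W$ has a basis $(a_l)$ with distinct orders at $x$.
Write $\zeta=\sum a_l\otimes b_l$. The Laurent coefficients of the $b_l$ at
$x$ lie in $F$, and the $a_l$ are independent over $F$. Hence
$\ord_x\zeta=\min_l\ord_xb_l$. The nonzero terms $a_lb_l^Q$ have distinct
orders modulo $Q$, so
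$\ord_x\zeta^{[Q]}=\min_l(\ord_xa_l+Q\ord_xb_l)$.
\end{proof}

\begin{lemma}[Comparison of sections]\label{lem:sections}
For every integral weight $c$ and every power $Q$ of $q_0$,
\[
 h^0(E(Qc))=Q\,h^0(\widehat E(c))+O(Q+|c|).
\]
\end{lemma}

\begin{proof}
For each $x\in S$, choose an effective divisor $B_x$, with support not
containing $x$, such that all coefficients of
$\ell_{x,1},\ldots,\ell_{x,d}$ lie in $H^0(B_x)$. Choose an integer
$\beta\geq0$ such that, for each $x\in S$, we have $\deg B_x\leq\beta$ and
the entries of the inverse of the coefficient matrix have order at least
$-\beta$ at $x$. Put
\[
 D=(|c|+\beta)\sum_{x\in S}x,\qquad V=H^0(D)^d,\qquad N=\dim_FV.
\]
By Riemann--Roch, $N=d\deg D+O(1)=O(1+|c|)$.

\smallskip
\noindent\textit{The frozen equations.}
Since the frozen forms are constant and independent, every section of
$\widehat E(c)$ lies in $\kk\otimes V$. A basis of $V$ identifies this
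space with $\kk^N$. The frozen conditions \eqref{eq:conditions} at $x$
require certain Laurent coefficients of $\widehat\ell_{x,i}(v)$ to vanish.
They are therefore linear equations on $\kk^N$ with coefficients in
$H^0(B_x)$. Let $\rho$ be the rank of the system formed by all these
equations, and select $\rho$ independent equations from it. Then
$h^0(\widehat E(c))=N-\rho$.

Put
\[
 W=H^0\big((Q-\beta-1)o\big),\qquad
 W_x=H^0\big((Q-\beta-1)o+B_x\big)\supset W.
\]
The divisor defining $W_x$ has degree less than $Q$, and its support does
not contain $x$. Thus $W_x$ satisfies the hypothesis of
Lemma~\ref{lem:orders}, and
\[
 Q-\beta-g\leq\dim_FW\leq\dim_FW_x\leq Q.
\]
Let $Z$ be the $F$-space of sections of $\widehat E(c)$ that lie in
$W\otimes V=W^N$. A solution of the system is determined by $N-\rho$ of its
coordinates, so $\dim_FZ\leq(N-\rho)Q$. On the other hand, each selected
equation maps $W^N$ into some $W_x$, so
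$\dim_FZ\geq N\dim_FW-\rho Q$. Consequently,
\begin{equation}\label{eq:Z}
 \dim_FZ=Q\,h^0(\widehat E(c))+O(N).
\end{equation}

\smallskip
\noindent\textit{The original equations.}
Let $Y=H^0(QD+Qo)^d$, so that $\dim_FY=QN+O(Q)$. By
Lemma~\ref{lem:orders}, the substitution maps $W\otimes V$ injectively into
$Y$. Its image $Y'$ has codimension $O(Q+N)$.

Let $Z'$ be the space of sections of $E(Qc)(Qo)$. Their coordinates have
order at least $-Q|c|-\beta$ at the points of $S$. Hence $Z'$ is the
subspace of $Y$ defined by \eqref{eq:conditions} with $w=Qc$. If
$v\in W\otimes V$, then $\widehat\ell_{x,i}(v)\in W_x\otimes L$, so
\eqref{eq:intertwine} and Lemma~\ref{lem:orders} give
\[
 \ord_x\ell_{x,i}(v^{[Q]})\geq Qc_{x,i}
 \quad\Longleftrightarrow\quad
 \ord_x\widehat\ell_{x,i}(v)\geq c_{x,i}.
\]
Thus $Z'\cap Y'$ is the image of $Z$, and
$\dim_FZ'=\dim_FZ+O(Q+N)$. Finally,
$0\leq\dim_FZ'-h^0(E(Qc))\leq dQ$. Together with \eqref{eq:Z}, this proves
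the lemma.
\end{proof}

\begin{lemma}[Comparison of polygons]\label{lem:polygons}
For every integral weight $c$, every power $Q$ of $q_0$ and
$1\leq r\leq d$,
\begin{equation}\label{eq:comparison}
 P_r(Qc)=Q\widehat P_r(c)+O(Q+|c|).
\end{equation}
\end{lemma}

\begin{proof}
For $y\in\R$, put
\[
 G(y)=\max_{0\leq j\leq d}\big(Q^{-1}P_j(Qc)+jy\big),\qquad
 \widehat G(y)=\max_{0\leq j\leq d}\big(\widehat P_j(c)+jy\big).
\]
Fix $x\in S$. For $y\in\Z$, subtracting $y$ from every $c_{x,i}$ twists
$\widehat E(c)$ by $yx$ and $E(Qc)$ by $Qyx$. Lemmas~\ref{lem:sections}
and~\ref{lem:standard}(1) therefore give
\begin{equation}\label{eq:legendre}
 G(y)-\widehat G(y)=O\Big(1+\frac{|c|+|y|}{Q}\Big).
\end{equation}
Both functions are $d$-Lipschitz, so \eqref{eq:legendre} holds for all real
$y$. By concavity of the polygons,
\[
 Q^{-1}P_r(Qc)=\min_y\big(G(y)-ry\big),\qquad
 \widehat P_r(c)=\min_y\big(\widehat G(y)-ry\big).
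\]
Each minimum is attained at the negative of the $r$th slope of the
corresponding rescaled polygon, which is $O(1+|c|)$ by \eqref{eq:size}.
Applying \eqref{eq:legendre} at these two points gives
\eqref{eq:comparison}.
\end{proof}

\section{The limiting polygon}\label{sec:limit}

Let $\varphi$ be the $\kk$-linear endomorphism of the field $\widehat L$
given by $\varphi(a\otimes b)=a\otimes b^{q_0}$. It comes from a morphism
$\widehat C\to\widehat C$ of degree $q_0$ under which each $x\in S$ pulls
back to $q_0x$, and it fixes the coefficients of the frozen forms. Write
$\varphi U$ for the $\widehat L$-span of the image of a subspace
$U\subset\widehat L^d$. By \eqref{eq:degree},
\begin{equation}\label{eq:frobenius}
 \widehat\deg_{q_0w}(\varphi U)=q_0\,\widehat\deg_wU.
\end{equation}
Hence $\widehat P_r(q_0w)\geq q_0\widehat P_r(w)$. In view of
\eqref{eq:size}, the nondecreasing limit
\begin{equation}\label{eq:limit}
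 \Pi_r(w)=\lim_{j\to\infty}q_0^{-j}\widehat P_r(q_0^jw)
\end{equation}
exists. It is concave in $r$ and $1$-Lipschitz in $w$, and
$\Pi_r(q_0w)=q_0\Pi_r(w)$.

\begin{theorem}\label{thm:general}
For every real weight $w$ and $1\leq r\leq d$,
\[
 \widehat P_r(w)=\Pi_r(w)+O(1),\qquad
 P_r(w)=\Pi_r(w)+O\big(1+\sqrt{|w|}\big).
\]
\end{theorem}

\begin{proof}
Let $c$ be integral, and let $Q,R$ be powers of $q_0$. Applying
\eqref{eq:comparison} in two ways to $P_r(QRc)$, we obtain
\[
 Q\widehat P_r(Rc)=QR\,\widehat P_r(c)+O(QR+R|c|).
\]
Divide by $QR$, let $Q\to\infty$, and then let $R\to\infty$. This gives
$\Pi_r(c)=\widehat P_r(c)+O(1)$. The first assertion follows by rounding
$w$.

For the second, we may assume $|w|\geq1$. Choose a power $Q$ of $q_0$ with
$Q\leq\sqrt{|w|}<q_0Q$, and an integral weight $c$ with $|w-Qc|=O(Q)$. Then
$|c|=O(Q)$, and
\[
 P_r(w)=P_r(Qc)+O(Q)=Q\widehat P_r(c)+O(Q)
 =\Pi_r(Qc)+O(Q)=\Pi_r(w)+O(Q).\qedhere
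\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $K'\subset K_\infty$ be a finite extension of $K$ containing the
entries of $A$. It is separable, because $K_\infty/K$ is separable. Choose
a finite Galois extension $L/K$ containing $K'$. Let $\F_{q_0}$ be its
constant field, $C$ its curve, and $S$ the set of points above $\infty$.
After enlarging the constants, we may assume that the points of $S$ are
rational and that $C$ has another rational point $o$.

Choose $x_0\in S$ inducing on $K'$ the place given by $K'\subset K_\infty$.
Let $\ell_1,\ldots,\ell_d$ be the components of $(u+Av,v)$, and put
$\ell_{\sigma x_0,i}=\sigma\ell_i$ for
$\sigma\in\operatorname{Gal}(L/K)$. This is well defined, since the
decomposition group of $x_0$ fixes $K'$. Let $\nu$ be the ramification
index above $\infty$, and define the weight $c_*$ by
\[
 (c_*)_{x,i}=\nu/m\quad(i\leq m),\qquad (c_*)_{x,i}=-\nu/n\quad(i>m).
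\]

Let $t\geq0$ be an integer multiple of $mn$. The module $\F_q[X]^d$ and the
unit ball of $\|\cdot\|_{A,t}$ define a vector bundle on $\mathbb P^1$,
whose pullback to $C$ is $E(tc_*)$. This bundle splits as
$\bigoplus_i\cO(a_i)$ with $a_1\geq\cdots\geq a_d$. In other words,
$\F_q[X]^d$ has a basis $(b_i)$ such that $(X^{a_i}b_i)$ is a basis of the
unit ball. Hence $h_{A,i}(t)=-a_i$, while $E(tc_*)$ is a sum of line
bundles of degrees $\nu|S|a_i$. Thus
\[
 h_{A,1}(t)+\cdots+h_{A,r}(t)=-\frac{P_r(tc_*)}{\nu|S|}.
\]
Define $f_A$ on $[0,\infty)$ by
\begin{equation}\label{eq:fA}
 f_{A,1}(t)+\cdots+f_{A,r}(t)=-\frac{\Pi_r(tc_*)}{\nu|S|}
 \qquad(1\leq r\leq d).
\end{equation}
Theorem~\ref{thm:general} gives \eqref{eq:main} at positive multiples of
$mn$. Since $h_A$ and $f_A$ are Lipschitz, it holds for all $t\geq1$.
\end{proof}

Note that $f_{A,1}\leq\cdots\leq f_{A,d}$ and $\sum_if_{A,i}=0$. The
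following local description will be used for Theorem~\ref{thm:pairs}.

\begin{lemma}[Behavior at a gap]\label{lem:gap}
Suppose that $\gamma=2\Pi_r(w)-\Pi_{r-1}(w)-\Pi_{r+1}(w)>0$. Near $w$, the
function $\Pi_r$ is the minimum of finitely many affine functions with
rational coefficients. Their linear parts belong to a finite set
independent of $w$.
\end{lemma}

\begin{proof}
For a large power $R$ of $q_0$, the polygon $\widehat P(Rw)$ has a vertex
at $r$. We can therefore choose $R$ and an $r$-dimensional subspace $U$
such that $G(w')=R^{-1}\widehat\deg_{Rw'}U$ satisfies
$G(w)>\Pi_r(w)-\gamma/4$. For $w'$ near $w$, we then have
$G(w')>\Pi_r(w')-\gamma/3$, and the corresponding gap of $\Pi(w')$ exceeds
$\gamma/2$.

Let $c_j$ be an integral weight at bounded distance from $q_0^jRw'$. By
\eqref{eq:frobenius}, the subspace $\varphi^jU$ has degree
$q_0^jRG(w')+O(1)$ in $\widehat E(c_j)$. By Theorem~\ref{thm:general}, the
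polygon of this bundle is $q_0^jR\,\Pi(w')+O(1)$. For large $j$,
Lemma~\ref{lem:standard}(2) shows that $\varphi^jU$ has degree
$\widehat P_r(c_j)$. Hence $G(w')=\Pi_r(w')$. By \eqref{eq:degree}, $G$ has
the required form.
\end{proof}

\section{Specialization of the frozen constants}\label{sec:degeneration}

Keep the notation of the proof of Theorem~\ref{thm:main}, and regard $L$ as
a subfield of an algebraic closure $\overline K$. Put $\delta=[K':K]$. For
each of the $\delta$ embeddings $\sigma:K'\to\overline K$ over $K$, let
\[
 \cN_\sigma=\{(u,v)\in\overline K^d:u+\sigma(A)v=0\}.
\]

\begin{lemma}[Balanced reduction]\label{lem:balanced}
Suppose that, for some valuation of $\overline K$ and some basis of
$\overline K^d$, every $\cN_\sigma$ reduces to a coordinate subspace, and
each basis vector belongs to exactly $n\delta/d$ of these reductions. Then
$f_A=0$.
\end{lemma}

\begin{proof}
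For $x=\sigma x_0$, write $\cN_x=\cN_\sigma$. Each embedding of $K'$ occurs
for the same number of points $x\in S$. Let $t\geq0$ be a multiple of $mn$.
The conditions defining $\widehat E(tc_*)$ at $x$ say that a vector has
order at least $-\nu t/n$, and that its image modulo $\cN_x$ has order at
least $\nu t/m$.

Extend the constants from $\kk$ to $\overline K$ and use the given basis.
For each $x$, choose $m$ equations for $\cN_x$ with coefficients in the
valuation ring and with independent reductions. This ring contains $F$, so
the sections of $\widehat E(tc_*)(-o)$ are the solutions of a finite linear
system with coefficients in it. The rank of this system cannot increase
under reduction. Thus $h^0(\widehat E(tc_*)(-o))$ is at most the
corresponding dimension for the reduced subspaces.

Since these are coordinate subspaces, the bundle they define is a direct
sum of $d$ line bundles. Each has degree
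\[
 \frac{\nu t}{n}\cdot\frac{n|S|}{d}-\frac{\nu t}{m}\cdot\frac{m|S|}{d}=0,
\]
so it has no sections after twisting by $-o$. Lemma~\ref{lem:standard}(1)
now bounds $\widehat P_r(tc_*)$ from above independently of $t$. It follows
that $\Pi_r(tc_*)\leq0$ for all $t\geq0$. Since this concave polygon
vanishes at $r=0$ and $r=d$, it is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vanishing}]
(1) By Chebotarev's theorem, there is a finite place $\mathfrak p$ of $K$
that splits completely in $K'$. Let
$\sigma_1,\ldots,\sigma_\delta:K'\to K_{\mathfrak p}$ be the resulting
embeddings. We require $\cN_{\sigma_j}$ to reduce to the span of the
standard basis vectors with indices $j,\ldots,j+n-1$ modulo $d$. Graphs of
matrices are dense in the Grassmannian, so this is a nonempty open
condition on $\sigma_j(A)\in M_{m,n}(K_{\mathfrak p})$. By weak
approximation, the matrices over $K'$ satisfying all $\delta$ conditions
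are dense in $M_{m,n}(K_\infty)$. Since $d$ divides $\delta$,
Lemma~\ref{lem:balanced} applies to them.

(2) Take $m=1$ and $A=(\xi,\ldots,\xi^n)$. Let $|\cdot|'$ be an absolute
value on $\overline K$ above the given place. The conjugates of $\xi$ split
into groups $G_0,\ldots,G_n$ of size $l$, and there are
$\rho_1,\ldots,\rho_n\in\overline K$ such that
$|\xi'|'<|\rho_i|'<|\xi''|'$ for $\xi'\in G_{i-1}$ and $\xi''\in G_i$.
After a diagonal change of basis, $\cN_\sigma$ has the equation
\[
 \sum_{i=0}^n\frac{\sigma(\xi)^i}{\rho_1\cdots\rho_i}\,Y_i=0.
\]
If $\sigma(\xi)\in G_j$, the coefficient of $Y_j$ is strictly the largest,
so $\cN_\sigma$ reduces to $\{Y_j=0\}$. Lemma~\ref{lem:balanced} and
Theorem~\ref{thm:main} give $h_{A,1}(t)\geq-c_1(1+\sqrt t)$ for some
$c_1>0$ and all $t\geq0$.

Put $t=n\eta+c_2(1+\sqrt\eta)$. If $c_2$ is large enough, independently of
$\eta\geq0$, then $\eta-t/n<-c_1(1+\sqrt t)$. The lower bound for
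$\|(a_0,\ldots,a_n)\|_{A,t}$ must therefore come from its first term. Hence
\[
 \log_q|a_0+a_1\xi+\cdots+a_n\xi^n|\geq-t-c_1(1+\sqrt t),
\]
which is the required inequality.
\end{proof}

\section{Algebraic realization and singularity}\label{sec:realization}

It is convenient to replace a template $f$ by
\[
 e_i(s)=f_i(mns/d)+ms/d.
\]
The same change of variables takes $h_A$ to the logarithmic minima of the
norm $\max\{q^s|u+Av|,|v|\}$. For an integral template and an integer
$s\geq0$, we have $e(s)\in\Z^d$. On $[s,s+1]$, the coordinates in an
$m$-element set $I_s$ have slope one, and the others are constant.

\begin{proof}[Proof of Theorem~\ref{thm:realization}]
Put $z=1/X$ and $\cO=\F_q[[z]]$.

\smallskip
\noindent\textit{The bases.}
For integers $s\geq1$, the convexity condition gives
\[
 \#\{i\in I_s:e_i(s)\leq a\}\geq\#\{i\in I_{s-1}:e_i(s)\leq a\}
 \qquad(a\in\R).
\]
Hence the increasing bijection
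$\pi_s:I_{s-1}\setminus I_s\to I_s\setminus I_{s-1}$ satisfies
$e_{\pi_s(i)}(s)\leq e_i(s)$.

Let $(b_i^{(0)})$ be the standard basis of $\F_q[X]^d$, numbered so that
the vectors indexed by $I_0$ span the first $m$ coordinates. For $s\geq1$,
define a new basis by
\begin{equation}\label{eq:bases}
 b_i^{(s)}=b_i^{(s-1)}+X^{e_i(s)-e_{\pi_s(i)}(s)}\,b_{\pi_s(i)}^{(s-1)}
 \qquad(i\in I_{s-1}\setminus I_s),
\end{equation}
leaving the other vectors unchanged. Put
$\cL_s=\bigoplus_iz^{e_i(s)}\cO\,b_i^{(s)}$. By \eqref{eq:bases}, the
vectors $\beta_i=z^{e_i(s)}b_i^{(s-1)}$ also form a basis of $\cL_s$. In
particular, $z\cL_{s-1}\subset\cL_s\subset\cL_{s-1}$.

In $\cL_s/z\cL_s$, the image of $z\cL_{s-1}$ is spanned by the $\beta_i$
with $i\in I_{s-1}$. The image of $\cL_{s+1}$ is spanned by the $\beta_i$
with $i\notin I_{s-1}\cup I_s$ and the $\beta_i+\beta_{\pi_s(i)}$ with
$i\in I_{s-1}\setminus I_s$. Together these span the whole quotient, so
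$\cL_{s+1}+z\cL_{s-1}=\cL_s$. By induction,
\[
 \cL_s+z\cL_0=\cL_1=(z\cO)^m\times\cO^n\qquad(s\geq1).
\]
By Nakayama's lemma, $\cO^m\times\{0\}$ maps onto $\cL_0/\cL_s$. This
module is killed by $z^s$ and has length $ms$, so the kernel is
$z^s\cO^m\times\{0\}$. Thus for each $v\in\cO^n$ there is a unique $u$
modulo $z^s$ with $(u,v)\in\cL_s$. Letting $s\to\infty$ gives
$A\in M_{m,n}(\cO)$ such that
\begin{equation}\label{eq:balls}
 \cL_s=\{(u,v):|u+Av|\leq q^{-s},\ |v|\leq1\}.
\end{equation}
The logarithmic minima of $\F_q[X]^d$ with respect to $\cL_s$ are the
$e_i(s)$. Hence $h_A=f$ at all multiples of $mn/d$, and $h_A=f+O(1)$.

\smallskip
\noindent\textit{Algebraicity.}
Choose an integer $s_0\geq1$ such that $e(Qs)=Qe(s)$ for all real
$s\geq s_0$. Let $B_s$ be the matrix with columns $b_i^{(s)}$, and write
$B_s=B_{s-1}M_s$. A superscript $(Q)$ denotes entrywise $Q$th powers. For
$s\geq s_0$ and $Qs\leq s'<Q(s+1)$, we have $I_{s'}=I_s$. Hence
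$M_{Qs}=M_s^{(Q)}$ for $s>s_0$, while $M_{s'}$ is the identity if $s'>Qs_0$
is not divisible by $Q$. It follows that
\[
 \gamma=B_{Qs}\big(B_s^{(Q)}\big)^{-1}\in\operatorname{GL}_d(\F_q[X])
\]
is independent of $s\geq s_0$. Thus $y\in\cL_s$ implies
$\gamma y^{(Q)}\in\cL_{Qs}$ for $s\geq s_0$. Intersecting over $s$ and
using \eqref{eq:balls}, we find that the matrices
\[
 \gamma\begin{pmatrix}-A^{(Q)}\\ \operatorname{Id}_n\end{pmatrix}
 \qquad\text{and}\qquad
 \begin{pmatrix}-A\\ \operatorname{Id}_n\end{pmatrix}
\]
have the same column space. The entries of $A$ are therefore rational
functions over $K$ of their own $Q$th powers. Consequently, every
$K$-derivation of the finitely generated field $K(A)$ vanishes, and
$K(A)/K$ is algebraic.
\end{proof}

For $m=1$, an integral template amounts to raising one coordinate of $e$ at
a time, by integer amounts and preserving the ordering. One may pass from
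raising $e_i$ to raising $e_j$ exactly when $e_j\leq e_i$. Any ordered
vector of positive integers can be reached from zero by raising
$e_d,e_{d-1},\ldots,e_1$ in turn. It is therefore enough to specify one
period, from such a vector to $Q$ times that vector, and to continue by its
dilates.

\begin{proof}[Proof of Corollary~\ref{cor:singular}]
Take a power $Q>d$ of $q$. Start with $e_1=\cdots=e_k=1$ and
$e_{k+1}=\cdots=e_d=Q$, and use the following period.
\begin{enumerate}
 \item Raise $e_k$ to $Q$.
 \item Raise $e_d,e_{d-1},\ldots,e_{k+1}$ by one each, and repeat until
 they all equal $Q^2$.
 \item Raise $e_{k-1},\ldots,e_1$ in turn to $Q$.
\end{enumerate}
All passages are allowed, including the passage to the next period.

During the first two stages, $e_{k-1}=1$ is smaller than the mean of the
coordinates. During the third, $e_{k-1}\leq Q<Q^2/d$, so the same is true.
Throughout the period, $e_d\leq e_{k+1}+1$ and $e_1\leq e_{k+1}-(Q-1)$.
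Since $Q>d$, the coordinate $e_{k+1}$ exceeds the mean. Hence
$f_{k-1}<0<f_{k+1}$ on a closed period, and self-similarity gives the
linear bounds. Every gap vanishes at the beginning or at the end of the
first stage of each period. Theorem~\ref{thm:realization} now gives the
required vector.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pairs}]
Let $e_1(s)$ be the first logarithmic minimum of
$\max\{q^s|u+Av|,|v|\}$, and write $f=f_A$. The definition of
$\widehat\omega$ and Theorem~\ref{thm:main} give
\begin{equation}\label{eq:uniform}
 \frac1{1+\widehat\omega(A)}=\limsup_{s\to\infty}\frac{e_1(s)}s
 =\frac13+\frac23\max_{t>0}\frac{f_1(t)}t.
\end{equation}

\smallskip
\noindent\textit{Rationality.}
We have $\widehat\omega(A)\geq2$ because $f_1\leq0$, and
$\widehat\omega(A)<\infty$ by Liouville's inequality. Let the maximum in
\eqref{eq:uniform} be attained at $\tau$. We must show that
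$f_1(\tau)/\tau$ is rational, and may assume that $f(\tau)\neq0$.

If $f_1(\tau)<f_2(\tau)$, put $G=f_1$. Otherwise
$f_1(\tau)=f_2(\tau)<f_3(\tau)$, and we put $G=(f_1+f_2)/2$. In both cases
$G(\tau)=f_1(\tau)$, and Lemma~\ref{lem:gap} shows that near $\tau$ the
function $G$ is a maximum of finitely many rational affine functions. If
$\tau$ is rational, we are done. Otherwise $G(t)=at+b$ near $\tau$, with
$a,b\in\mathbb Q$, and it suffices to show that $b=0$.

Suppose that $b\neq0$. Then $G(t)/t>f_1(\tau)/\tau$ on an open interval $J$
with endpoint $\tau$, so $f_1<G$ on $J$. Thus we are in the second case,
and $f_1<f_2$ on $J$. By Lemma~\ref{lem:gap}, $f_1$ is convex on $J$, with
rational affine pieces whose slopes lie in a finite set. It therefore has
finitely many pieces. The piece adjacent to $\tau$ differs from $G$ and
agrees with it at $\tau$. This forces $\tau$ to be rational, a
contradiction.

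\smallskip
\noindent\textit{Realization.}
The polynomial $Y^3+XY+1$ is irreducible over $K$ and has a root in
$K_\infty$. Theorem~\ref{thm:vanishing}(1) therefore gives an algebraic
pair with $f_A=0$, and hence $\widehat\omega(A)=2$.

Now let $\rho=a_1/a_0>1$, where $a_0,a_1$ are positive integers. Choose a
power $Q\geq\rho^2$ of $q$, and put $a_{j+2}=Qa_j$. Starting from
$(a_j,a_j,a_{j+1})$, raise $e_2$ to $a_{j+1}$, then $e_3$ to $a_{j+2}$, and
then $e_1$ to $a_{j+1}$. Doing this for $j=0,1,\ldots$ gives an integral
template that is eventually self-similar with ratio $Q$. The ratio
$e_1(s)/s$ decreases during the first two moves and increases during the
third, so
\[
 \limsup_{s\to\infty}\frac{e_1(s)}s
 =\max_j\frac{a_j}{2a_j+a_{j+1}}=\frac1{2+\rho}.
\]
By Theorem~\ref{thm:realization} and \eqref{eq:uniform}, there is an
algebraic pair with $\widehat\omega(A)=1+\rho$. In both constructions the
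exponent is finite, so $1,\alpha,\beta$ are linearly independent over $K$.
\end{proof}

\end{document}
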